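\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\Qbar{\overline{\Q}}
\def\Gal{\mathrm{Gal}}
\def\Sym{\mathrm{Sym}}
\def\Hom{\mathrm{Hom}}
\def\Fil{\mathrm{Fil}}
\def\Sp{\mathrm{Sp}\,}
\def\DdR{D_{\mathrm{dR}}}
\def\Ddif{D_{\mathrm{dif}}}
\def\R{\mathcal R}
\def\C{\mathcal C}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\A{\mathcal A}
\def\U{\mathcal U}
\def\OE{\mathcal O_{\mathcal E}}
\def\ve{\mathbf e}
\def\vv{\mathbf v}
\def\vu{\mathbf u}
\def\vw{\mathbf w}
\def\eps{\varepsilon}
\def\wt{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\title{Eisenstein Deformations and\\ Selmer Groups of Symmetric Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Greenberg's minimality conjecture, in its form for Selmer groups, for the odd symmetric powers on the whole $2$-adic eigencurve of tame level one. Thus for each odd $n\ge 3$, and for all but finitely many level one eigenforms $f$ of bounded slope, the central $2$-adic Bloch--Kato Selmer group of $\Sym^n f$ has rank zero or one, as the root number dictates. For the symmetric cube there are no exceptions: the rank is one for every level one eigenform. The main step is to compute (using $(\varphi,\Gamma)$-modules) the first order variation of the Selmer group at a critical Eisenstein series.
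\end{abstract}

\section{Introduction}

Calegari~\cite{Cal} studied deformations of reducible mod $p$ representations that are unramified outside $p$. Assuming that the relevant class groups are small, he identified the deformation rings with Eisenstein Hecke algebras of level $\Gamma_1(p)$ and $\Gamma_0(p^2)$, and answered a question of Gross and Lubin. That question arose from the Eisenstein descent~\cite{GL}, whose purpose is to compute ranks. In this paper we return to the ranks. We take $p=2$, where class groups give no trouble and \emph{every} form of level one is Eisenstein, and we ask for the Selmer ranks of all the odd symmetric powers of such a form.

Greenberg~\cite{Gr} conjectured that in a $p$-adic family of modular forms the central rank is almost always as small as the root number allows (see~\cite{Vigni} for a recent account). One expects the same of $\Sym^n f$ for every odd $n$. Earlier work has concentrated on $n=3$. Wang~\cite{Wang} proved in weight two, under further hypotheses, that the Selmer rank is one if a diagonal class is non-zero. Loeffler and Zerbes~\cite{LZ} treated level one forms at critical points where the $L$-function does not vanish, which excludes the centre. In the other direction, Bella\"{\i}che--Chenevier~\cite{BC09} and Mundy~\cite{Mundy} constructed Selmer classes when the root number is $-1$, assuming parts of Arthur's conjectures. None of these results determines the central rank for infinitely many forms of level one. We do so for every odd $n\ge 3$.

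\medskip

Our method uses neither Euler systems nor automorphic forms on larger groups. It starts from a simple observation. For an Eisenstein representation of dimension $2m$, the Selmer group is the intersection of two Lagrangians in a quadratic space of dimension $2m$. In a family,
\begin{itemize}
\item[(i)] the dimension of the intersection is at most $m$ and has constant parity;
\item[(ii)] at any point the intersection carries an alternating form, whose nullity bounds the generic dimension.
\end{itemize}
We compute this form at the critical Eisenstein series, using the description of the eigencurve there which is due to Bella\"{\i}che and Chenevier~\cite{BC06}. At these points the Selmer rank is about $m/2$. The form turns out to depend only on the relative position of three lines in a plane. What remains unknown is the position of the Selmer group inside the local cohomology, which is a transcendental matter. We show that after twisting by the quadratic character of $\Q(\sqrt2)$ this position has a limit as the weight grows. In the limit the Pfaffian is the integral of a positive function.

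\medskip

Several ingredients are borrowed. Parity in families and the alternating form go back to Nekov\'a\v{r}~\cite{Nek}, and Pottharst and Xiao~\cite{PX} extended the parity argument to finite slope. Burungale, Kobayashi, Nakamura and Ota~\cite{BKNO} exploit the fact that for $m=1$ there are only two Lagrangians; our treatment of the cube is the analogue for $m=2$. We pass between components of the eigencurve by the device of Newton and Thorne~\cite{NT}.

The results concern Selmer groups at primes above $2$, and we prove nothing about the order of vanishing of $L$-functions. For $n\ge5$ we do not determine the finite sets of exceptions.

\section{Results}

Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $2$ and $\infty$, and let $G_2=\Gal(\Qbar_2/\Q_2)$. Let $\chi$ be the $2$-adic cyclotomic character, of Hodge--Tate weight $1$. We use $\chi$ to identify characters of $G$ with characters of $\Z_2^\times$. We normalize $v(2)=1$ and $|2|=1/2$. Modular forms have coefficients in $\Qbar_2$, and $\rho_f$ is the representation on which an arithmetic Frobenius at $\ell$ has trace $a_\ell(f)$.

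\begin{df}
A cuspidal newform $f$ is \emph{admissible} if its weight $k$ is even and its level is a power of $2$ equal to the conductor of its character. A \emph{self-dual twist} of $f$ is a representation $V=\rho_f^\vee\otimes\theta$, where $\theta$ is a character of $G$ with $\theta^2=\chi\det\rho_f$.
\end{df}

Every eigenform of level one is admissible, and for such a form one may take $\theta=\chi^{k/2}$. Throughout the paper $n=2m-1\ge3$ is odd. If $V$ has rank two and determinant $\chi$, we put
$$W_n(V)=(\Sym^nV)(1-m).$$
This has a perfect alternating pairing with values in the cyclotomic character. For a self-dual twist of an admissible form, the positive Hodge--Tate weights of $W_n(V)$ are
$$a_j=k/2+j(k-1),\qquad 0\le j<m.$$
The real place contributes $\prod(-1)^{a_j}$ to the root number, and the place $2$ contributes $(\theta\chi^{-k/2})(-1)^m$. The root number is therefore
$$w_n=\theta(-1)^m(-1)^{m(m-1)/2}.$$
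For $\theta=\chi^{k/2}$ this equals $i^k,\,-1,\,-i^k,\,+1$ according as $n\equiv1,3,5,7 \bmod 8$. The Bloch--Kato Selmer group $H^1_f(\Q,W_n(V))$ consists of the classes in $H^1(G,W_n(V))$ whose restriction to $G_2$ lies in $H^1_f$. We prove the following theorem.

\begin{theorem}\label{thm:main}
Fix an odd $n\ge3$, a level $2^e\ge1$ and a real number $h$. For all but finitely many admissible forms $f$ of level $2^e$ and arbitrary weight with $v(a_2(f))\le h$, and for every self-dual twist $V$ of $f$,
$$\dim H^1_f(\Q,W_n(V))=\begin{cases}0&\text{if } w_n=+1,\\ 1&\text{if } w_n=-1.\end{cases}$$
\end{theorem}

The theorem applies to infinitely many forms of level one as soon as $h\ge3$, as one sees from the Coleman family through $\Delta$. We deduce it from Theorem~\ref{thm:generic}, which gives the generic rank on every component of the eigencurve. For the cube we need no bound on the slope and there are no exceptions.

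\begin{theorem}\label{thm:cube}
If $V$ is a self-dual twist of an admissible form, then $H^1_f(\Q,W_3(V))$ has dimension one. In particular, for every cuspidal eigenform $f$ of level one and weight $k$,
$$\dim H^1_f\bigl(\Q,(\Sym^3\rho_f)(2-3k/2)\bigr)=1.$$
\end{theorem}

\section{Generalities on Eisenstein representations}

This section collects known facts. Let $\Pi$ be the maximal pro-$2$ quotient of $G$, and let $c\in\Pi$ be a complex conjugation. By a theorem of Markshaitis~\cite{Mark}, $\Pi$ is the free pro-$2$ product of $\langle c\rangle=\Z/2\Z$ and a copy of $\Z_2$, with generator $g$ say. By a theorem of Tate~\cite{Tate}, every semisimple representation $G\to\mathrm{GL}_2(\overline{\mathbf F}_2)$ is trivial. Hence every two dimensional $2$-adic representation of $G$ factors through $\Pi$.

\begin{lemma}\label{lem:pi}
The map $G_2\to\Pi$ is surjective. Let $M$ be a continuous $\Pi$-module which is finitely generated over $\Z_2$ or over a $\Q_2$-affinoid algebra, and let $M^-=M^{c=-1}$.
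\begin{enumerate}
\item $H^1(G,M)=H^1(\Pi,M)$, and this group injects into $H^1(G_2,M)$.
\item Evaluation at $c$ and $g$ identifies the cocycles $Z^1(\Pi,M)$ with $M^-\oplus M$.
\item If $M$ is a finite dimensional $\Q_2$-vector space, then $H^2(\Pi,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Frattini quotient of $\Pi$ is the Galois group of $\Q(\zeta_8)$, in which $2$ is totally ramified. This gives the surjectivity. Part~1 follows from inflation--restriction, since the kernel of $G\to\Pi$ has no non-trivial pro-$2$ quotient. Part~2 is the universal property of the free product. Part~3 holds because $\Pi$ has a free pro-$2$ subgroup of index two.
\end{proof}

Now let $\mathcal O$ be a discrete valuation ring with uniformizer $\varpi$ and residue field $E$ of characteristic zero. Let $N$ be a free $\mathcal O$-module of rank $2m$ with a perfect symmetric pairing. Let $L,L'\subset N$ be Lagrangian, that is, isotropic direct summands of rank $m$. Let $S$ be the intersection of their reductions modulo $\varpi$. Given $s,s'\in S$, choose lifts $\wt s\in L$ and $\wt s\,'\in L'$, and define $B(s,s')\in E$ by
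$$\langle\wt s,\wt s\,'\rangle\equiv\varpi B(s,s') \bmod \varpi^2.$$
This does not depend on the lifts.

\begin{lemma}\label{lem:lagr}
The form $B$ is alternating. The rank of $L\cap L'$ is congruent to $\dim S$ modulo $2$, and is at most the nullity of $B$.
\end{lemma}

\begin{proof}
If $s=s'$, then $-2\langle\wt s,\wt s\,'\rangle=\langle\wt s-\wt s\,',\wt s-\wt s\,'\rangle$ is divisible by $\varpi^2$. The congruence is the standard fact that the Grassmannian of Lagrangians has two connected components, which are distinguished by the parity of the intersection with a fixed Lagrangian. Finally $L\cap L'$ is the kernel of the pairing $L\times L'\to\mathcal O$. In suitable bases this pairing has block diagonal matrix $(1,\varpi P)$, where $P$ reduces to the matrix of $B$.
\end{proof}

\subsection{The General Strategy}

We apply Lemma~\ref{lem:lagr} to the local rings of the eigencurve. The module $N$ is the local cohomology at $2$, the submodule $L$ is the global cohomology, and $L'$ comes from the triangulation. At a classical cusp form $S$ is the Bloch--Kato Selmer group. At a suitable Eisenstein series we show that $B$ has nullity at most one. This gives one component of minimal generic rank for each value of $\theta(-1)$. A form of level $8$ and its twist give two points of the eigencurve with the same Selmer group, and there are enough such pairs to reach all the other components.

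The two local computations that this requires, Theorems~\ref{thm:pairing} and~\ref{thm:limit}, are postponed to Section~\ref{sec:phigamma}.

\section{Deformations along the eigencurve}

\subsection{The Self-Dual Eigencurve}

Let $\C$ be the locus of positive slope in the $2$-adic eigencurve of tame level one~\cite{CM,Buz}. Its complement is the ordinary Eisenstein family. A point $x$ has a representation $\rho_x$, a $U_2$-eigenvalue $\alpha_x$, and a weight $\kappa_x=\chi\det\rho_x$, which is an even character. The part of $\C$ where $v(\alpha)$ is bounded and $\kappa(5)$ lies in a closed disc is quasi-compact. We use three theorems about $\C$.

\begin{enumerate}
\item[(a)] (Buzzard--Kilford~\cite{BK}.) Over the annulus $0<v(\kappa(5)-1)<3$, the curve $\C$ is a disjoint union of copies $\C_i$, $i\ge1$, of this annulus. On $\C_i$ one has $v(\alpha)=i\cdot v(\kappa(5)-1)$.
\item[(b)] (Hattori--Newton~\cite{HN}.) An irreducible component of finite degree over weight space is finite over weight space.
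\item[(c)] (Bella\"{\i}che--Chenevier~\cite{BC06}.) For even $k\ge4$, the curve $\C$ is smooth at the critical Eisenstein point, where $\rho=1\oplus\chi^{k-1}$ and $\alpha=2^{k-1}$. The ideal of reducibility in its local ring is the maximal ideal.
\end{enumerate}

As noted in~\cite{HN}, it follows that \emph{every irreducible component of $\C$ contains infinitely many $\C_i$}. Otherwise the component has finite degree, and so is finite. The norm of $\alpha$ is then an invertible function on an open disc. It has constant absolute value, contrary to~(a).

Let $\X$ be the normalization of the space of pairs $(x,\theta)$ with $x\in\C$ and $\theta^2=\kappa_x$. It is a smooth curve, finite over $\C$. The sign $\theta(-1)$, and with it $w_n$, is constant on each component. Let $\delta$ be the character of $\Q_2^\times$ with $\delta(2)=\alpha$ and $\delta|_{\Z_2^\times}=\theta$.

We write $D(V)$ for the $(\varphi,\Gamma)$-module of $V|_{G_2}$ over the Robba ring $\R$. The curve $\X$ has an admissible cover by connected affinoids $\Sp A$ with the following data (\cite{CM}, \cite{Kisin}, \cite[\S6.4]{KPX}). There is a free $A$-module $V_A$ of rank two with an action of $\Pi$ which realizes $\rho^\vee\otimes\theta$. There is also a map
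$$\iota:\R_A(\delta)\to D(V_A)$$
which is non-zero in every fibre. At all but finitely many points of $\Sp A$ the fibre $V_x$ is absolutely irreducible and $\iota_x$ is unique up to a scalar, so the fibres there do not depend on any choices. Put $W_A=W_n(V_A)$ and
$$D^+_A=\R_A(\delta^m)\otimes(\Sym^{m-1}D(V_A))(1-m).$$
Multiplication by $\iota^m$ maps $D_A^+$ to $D(W_A)$, with isotropic image.

\begin{df}
A point $x\in\Sp A$ is \emph{good} if $H^0$ and $H^2$ vanish for both $D_x^+$ and $D(W_x)$, and $H^1(D^+_x)\to H^1(G_2,W_x)$ is injective. For such a point we put
$$S_x=H^1(\Pi,W_x)\cap H^1(D^+_x)\subset H^1(G_2,W_x).$$
\end{df}

The cohomology of a $(\varphi,\Gamma)$-module over $A$ is computed by a perfect complex which commutes with base change, and it satisfies Tate duality and the Euler characteristic formula~\cite{KPX}. Let $x$ be good, and localize at $x$. Then $N=H^1(G_2,W_A)$ is free of rank $2m$ with a perfect symmetric pairing, and $L'=H^1(D_A^+)$ is Lagrangian. Since $\dim W_x^-=m$ and $H^0(\Pi,W_x)=0$, Lemma~\ref{lem:pi} shows that $L=H^1(\Pi,W_A)$ is free of rank $m$, commutes with base change, and is a direct summand of $N$. It is isotropic by part~3 of that lemma, applied at each point. Thus Lemma~\ref{lem:lagr} applies, and we obtain an alternating form $B_x$ on $S_x$.

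\begin{lemma}\label{lem:generic}
For each component $\Y$ of $\X$ there is an integer $r(\Y)$ such that all but finitely many points of each $\Sp A\subset\Y$ are good and have $\dim S_x=r(\Y)$. At every good point of $\Y$,
$$r(\Y)\equiv\dim S_x \bmod 2,\qquad r(\Y)\le\mathrm{nullity}(B_x)\le\dim S_x\le m.$$
\end{lemma}

\begin{proof}
Goodness is Zariski open in $\Sp A$. Take a point where $\theta$ has irrational Sen weight $w$. The Sen weights $w$ and $1-w$ of $V_x$ do not differ by an integer, so $\iota_x$ has saturated image. All the rank one constituents of $D_x^+$ and of $D(W_x)/D_x^+$ have irrational weight, and hence have no $H^0$ or $H^2$. So this point is good. Since $A$ is a Dedekind domain, there is a generic rank on $\Sp A$. The generic ranks agree on overlaps, and $\Y$ is connected. The rest is Lemma~\ref{lem:lagr}.
\end{proof}

A self-dual twist $V$ of an admissible form $f$ defines a point $x$ of $\X$ (if there are several, choose one). In level one we take for $\alpha$ a root of the Hecke polynomial at $2$ of least valuation. In higher level we take $\alpha=a_2(f)$, and then $2^{k-1}/\alpha$ is the $U_2$-eigenvalue of the conjugate form. As there are no ordinary cusp forms, in both cases $0<v(\alpha)<k-1$.

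\begin{lemma}\label{lem:classical}
Such a point $x$ is good, and $S_x=H^1_f(\Q,W_n(V))$.
\end{lemma}

\begin{proof}
If the image of $\iota_x$ were not saturated, its saturation would have weight $1-k/2$ and slope $v(\alpha)-(k-1)<0$. This is impossible inside an \'etale module. Hence $D^+_x$ is a saturated submodule of $D(W_x)$ with Hodge--Tate weights $a_j>0$. The representation $W_x$ is potentially crystalline. It is pure of weight $-1$ at $2$, since $\alpha$ has complex absolute value $2^{(k-1)/2}$. So $1$ is not an eigenvalue of crystalline Frobenius on any subquotient of $D(W_x)$ or on its Tate dual. The required groups $H^0$ and $H^2$ therefore vanish, and $H^1(D_x^+)=H^1_f(D_x^+)$ injects into $H^1_f(G_2,W_x)$. Both spaces have dimension $m$ (compare~\cite[\S2.3]{PX}). We conclude by Lemma~\ref{lem:pi}.
\end{proof}

\subsection{Eisenstein Deformations}\label{sec:eis}

Let $k\ge4$ be even and put $b=k-1$. Let $\eps$ be the quadratic character of $\Q(\sqrt2)$, so that $\eps(-1)=1$ and $\eps(5)=-1$. Let $x\in\X(\Q_2)$ be the critical Eisenstein point of weight $k$ with
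$$\theta=\eps\chi^{k/2}.$$
By Ribet's lemma~\cite{Ribet} we may choose the lattice $V_A$ near $x$ so that its fibre is $V=V_0\otimes\theta\chi^{-b}$, where
$$0\to\Q_2(b)\to V_0\to\Q_2\to0$$
is non-split. By Lemma~\ref{lem:pi} this extension remains non-split over $G_2$.

We write down $D(V_0)$ in Section~\ref{sec:example}. We shall see that $V_0$ is crystalline, and that the following three lines in $\DdR(V)$ are distinct: the line coming from the subrepresentation of $V$, the line coming from $\iota_x$, and $\Fil^0$. Choose respective generators $X,Y,Z$ such that
$$Y=X+Z.$$
Let $W=W_n(V)$ and $D^+=D_x^+$. Up to a scalar we identify $\DdR(W)$ with the forms of degree $n$ in $X$ and $Z$. For $0\le i\le n$, let $F_i\subset W$ be the subrepresentation of elements divisible by the $i$th power of the stable line of $V$. Then $\DdR(F_m)$, $\DdR(D^+)$ and $\Fil^0\DdR(W)$ consist of the multiples of $X^m$, $Y^m$ and $Z^m$ respectively. Any two of these spaces are complementary. The first has the basis
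$$h_j=X^{m+j}Z^{m-1-j},\qquad 0\le j<m,$$
and $F_{m+j}/F_{m+j+1}$ is the character $\eps\chi^{a_j}$.

Each of $W$, $F_i$ and $D^+$ is the twist by $\eps$ of a crystalline object. So their local $H^0$ and $H^2$ vanish, and the exponential map is injective on $\DdR/\Fil^0$. For $F_m$ and $D^+$ all weights are positive, and the exponential map is an isomorphism $\DdR\to H^1$. It follows that $x$ is good and that $H^1(D^+)=H^1(G_2,F_m)$ inside $H^1(G_2,W)$. Applying Lemma~\ref{lem:pi} to $W/F_m$ and to $F_m$, we find that
$$S_x=H^1(\Pi,F_m),\qquad \dim S_x=\#I,\qquad I=\{\,0\le j<m: a_j \text{ is odd}\,\}.$$
The set $I$ consists of all $j$ of one parity, and $(-1)^{\#I}=w_n$. For $s\in S_x$ we write $\log s\in\DdR(F_m)$ for its inverse image under the exponential map.

Let $\beta$ be the alternating form on $\DdR(F_m)$ given for $r\ne s$ by
$$\beta(h_r,h_s)=d_rd_s\cdot\frac{r-s}{(r+s)(r+s+1)},\qquad d_r=(-1)^r\frac{(m+r)!}{r!}.$$
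Its matrix does not depend on $k$.

\begin{theorem}\label{thm:pairing}
The form $B_x(s,s')$ is a non-zero multiple of $\beta(\log s,\log s')$.
\end{theorem}

\begin{theorem}\label{thm:limit}
There is a constant $C$, depending only on $m$, such that $\log S_x$ has a basis
$$h_r+\sum_{j>r}e_{rj}h_j\quad(r\in I),\qquad |e_{rj}|\le C\,b^m\,2^{-5b/4}.$$
\end{theorem}

It remains to examine $\beta$ on the limiting subspace.

\begin{lemma}\label{lem:pfaffian}
Let $r_0\in\{0,1\}$ and $J=\{r_0,r_0+2,\dots,r_0+2(2d-1)\}$. The alternating matrix indexed by $J$ with off-diagonal entries $(r-s)/((r+s)(r+s+1))$ is non-singular.
\end{lemma}

\begin{proof}
Put $p_r(y)=y^r$. The entries are the real integrals
$$\int_0^1(p_r'p_s-p_rp_s')(1-y)\,dy.$$
Expanding the Pfaffian as in~\cite{dB} gives
$$d!\,\mathrm{Pf}=\pm\int_{[0,1]^d}\det\bigl(p_r(y_1),p_r'(y_1),\dots,p_r(y_d),p_r'(y_d)\bigr)_{r\in J}\ \prod_i(1-y_i)\,dy_i.$$
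After column operations, the determinant is a confluent Vandermonde determinant in the $y_i^2$. It equals
$$\prod_i2y_i^{2r_0+1}\prod_{i<j}(y_i^2-y_j^2)^4,$$
so the integral is positive.
\end{proof}

Call a component $\Y$ \emph{minimal} if $r(\Y)\le1$ and $(-1)^{r(\Y)}=w_n$.

\begin{cor}\label{cor:one}
For each sign there is a minimal component on which $\theta(-1)$ has that sign.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:pfaffian}, $\beta$ has nullity at most one on the span of the $h_r$ with $r\in I$. (If $\#I$ is odd, omit its largest element.) By Theorem~\ref{thm:limit} the same holds on $\log S_x$ once $k$ is large. Theorem~\ref{thm:pairing} and Lemma~\ref{lem:generic} then show that the component through $x$ is minimal. Both signs occur, since $\theta(-1)=(-1)^{k/2}$.
\end{proof}

\subsection{The Other Components}

\begin{theorem}\label{thm:generic}
Every component of $\X$ is minimal.
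\end{theorem}

\begin{proof}
Fix the sign $\theta(-1)$. Over the annulus $0<v(\theta(5)-1)<1$, the curve $\X$ is a disjoint union of copies $\A_i$ of this annulus, with $\A_i$ lying over $\C_i$. Every component of $\X$ surjects onto a component of $\C$. So every component with the given sign contains infinitely many $\A_i$. Call $i$ minimal if $\A_i$ lies on a minimal component. It suffices to prove that all large $i$ are minimal.

By Corollary~\ref{cor:one} some $i$ is minimal. Let $i'\ge1$ have the opposite parity, and put $k=i+i'+1$. Choose $\theta$ of the given sign with $\theta^2=\eps\chi^k$. Then $v(\theta^2(5)-1)=1$ and $v(\theta(5)-1)=1/2$. The point $x\in\A_i$ above $\theta$ has slope $i$, and $0<i<k-1$. It is therefore classical~\cite{Coleman,BK}, and comes from a cusp form $f$ of weight $k$, level $8$ and character $\eps$. The newform attached to $f\otimes\eps$ has the same weight, level and character, and has slope $k-1-i=i'$. Together with the character $\theta\eps$, it defines a point $x'\in\A_{i'}$ with the same representation $V$. By Lemma~\ref{lem:classical}, $\dim S_{x'}=\dim S_x$.

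As $i'$ varies, the points $x$ are distinct and lie in one affinoid of $\A_i$. So for all but finitely many $i'$, the dimension of $S_x$ is the generic one. For these $i'$, Lemma~\ref{lem:generic} at $x'$ shows that $i'$ is minimal. Repeating the argument with one such $i'$ in place of $i$ deals with the other parity.
\end{proof}

The forms in Theorem~\ref{thm:main} give distinct points of a quasi-compact subset of $\X$. So that theorem follows from Theorem~\ref{thm:generic} and Lemmas~\ref{lem:generic} and~\ref{lem:classical}. If $n=3$, then $m=2$ and $w_3=-1$ on every component. At every good point $\dim S_x$ is then odd and at most $2$. This proves Theorem~\ref{thm:cube}.

\section{$(\varphi,\Gamma)$-Modules}\label{sec:phigamma}

In this section we prove Theorems~\ref{thm:pairing} and~\ref{thm:limit}. We keep the notation of Section~\ref{sec:eis}.

\subsection{Definitions}

Our references are~\cite{Berger,CC,Nak}. We use the coordinate $q=1+\pi$ on the open unit disc, and put $t=\log q$ and $\partial=q\,d/dq$. Then $\varphi(q)=q^2$, and $\sigma(q)=q^{\chi(\sigma)}$ for $\sigma\in\Gamma\simeq\Z_2^\times$. Let $\Lambda=\Z_2[[\pi]]$, and let $\OE$ be the $2$-adic completion of $\Lambda[1/\pi]$. Lattices in representations of $G_2$ correspond to \'etale $(\varphi,\Gamma)$-modules over $\OE$. The usual left inverse of $\varphi$ is denoted by $\psi$. A point of \emph{level $l$} is a root of unity of exact order $2^l$.

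Let $\gamma\in\Gamma$ satisfy $\chi(\gamma)=5$. The cohomology of $M$ over $\Q_2(i)$ is computed by the Herr complex $M\to M\oplus M\to M$, whose first differential is $d=(\varphi-1,\gamma-1)$. When $2$ is invertible, its invariants under $\pm1\in\Gamma$ compute $H^*(M)$.

For large $l$, expansion at level $l$ maps an element of $M[1/t]$ to $\Ddif(M)=\Ddif^+(M)[1/t]$. Suppose that $M$ is de Rham. Then $H^0(\Gamma,\Ddif(M))$ and $H^1(\Gamma,\Ddif(M))$ are both identified with $\DdR(M)$, and the corresponding groups for $\Ddif^+(M)$ with $\Fil^0\DdR(M)$. We use the following descriptions, which hold up to non-zero normalizing constants.
\begin{itemize}
\item For $v\in\DdR(M)$ one has $\exp(v)=d\Omega$, where $\Omega\in M[1/t]$ has expansion congruent to $v$ modulo $\Ddif^+(M)$ at every large level.
\item The map $\exp^*$ is the composite $H^1(M)\to H^1(M[1/t])\to H^1(\Gamma,\Ddif(M))$.
\item The maps $\exp$ and $\exp^*$ are adjoint under Tate duality.
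\end{itemize}

Let $\wt M$ be a deformation of $M$ over $\Q_2[\varpi]/\varpi^2$. The connecting map for the $\Gamma$-cohomology of $\Ddif(\wt M)$ is an endomorphism $\nu$ of $\DdR(M)$. It is functorial, acts as a derivation on tensor products, and preserves $\Fil^0$. It vanishes if and only if $\wt M$ is de Rham.

\subsection{An Example}\label{sec:example}

Since $H^1(G_2,\Q_2(b))$ has dimension one, there is only one non-split extension $V_0$ of $G_2$-representations. We now construct it. Recall that $b\ge3$ is odd. Put
$$z=\partial^{b-1}(1/\pi)\in\pi^{-b}\Lambda,\qquad z^\circ=z-(b-1)!\,t^{-b}.$$
Near $q=1$ there is an expansion in terms of Bernoulli numbers,
\begin{equation}\label{eq:bern}
z^\circ=\sum_{i\ge1}\frac{B_{b+i}}{b+i}\cdot\frac{t^i}{i!}.
\end{equation}
In particular $z^\circ$ vanishes at $q=1$. Hence
$$\Phi=\frac{(b-1)!}{1-2^{-b}}\,t^{-b}+\sum_{l\ge0}\varphi^l(z^\circ)$$
converges to a meromorphic function on the disc, and $(1-\varphi)\Phi=z$. At a point of level $l$, the polar part of $\Phi$ is $2^{-lb}(1-2^{-b})^{-1}(b-1)!\,t^{-b}$.

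Let $Y$ and $\vv_1$ be basis vectors fixed by $\varphi$, on which $\Gamma$ acts by $1$ and $\chi^b$. Put $\vv_2=Y-\Phi\vv_1$. Then
$$\varphi\vv_2=\vv_2+z\vv_1,\qquad \sigma\vv_2=\vv_2-\sum_{l\ge0}\varphi^l\bigl((\chi(\sigma)^b\sigma-1)z\bigr)\vv_1.$$
The function $(\chi(\sigma)^b\sigma-1)z=(\chi(\sigma)^b\sigma-1)z^\circ$ lies in $\pi\Lambda$, and so does the last sum. Thus $\vv_1$ and $\vv_2$ span an \'etale $(\varphi,\Gamma)$-module over $\OE$. The associated representation is crystalline, with periods $t^{-b}\vv_1$ and $Y$. It is non-split because $Y$ has poles at every level. We have therefore found $D(V_0)$, together with a lattice $T_0\subset V_0$. By Lemma~\ref{lem:pi}, this lattice is stable under $\Pi$.

We identify the span of the periods with $\DdR(V_0)$ by expansion at level $3$. (Equivalently, apply $\varphi^{l-3}$ and expand at a large level $l$.) Put
$$\mu=\frac{2^{-3b}(b-1)!}{1-2^{-b}},\qquad X=\mu t^{-b}\vv_1,\qquad Z=Y-X=\vv_2+\Psi\vv_1,$$
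where
\begin{equation}\label{eq:Psi}
\Psi=z+\varphi(z)+\varphi^2(z)+\sum_{l\ge3}\varphi^l(z^\circ).
\end{equation}
Then $Z$ has no pole at level $3$, and spans the Hodge line. After untwisting, $\iota_x$ becomes a non-zero map $t^b\R\to D(V_0)$. It therefore picks out the period fixed by $\varphi$, which is $Y$. So $X$, $Y$ and $Z$ span distinct lines, as claimed in Section~\ref{sec:eis}. Since $v((b-1)!)\le b$, we have
\begin{equation}\label{eq:mu}
|\mu|\ge2^b.
\end{equation}

\subsection{The First Order Pairing}

Let $\varpi$ be a uniformizer of $A$ at $x$. We denote reduction modulo $\varpi^2$ by a tilde. Choose a basis $\vu_1,\vu_2$ of $\wt V$ such that $\vu_1$ reduces to a generator of the stable line of $V$.

\begin{lemma}\label{lem:nu}
There is a $\tau\ne0$ such that $\nu Y=\tau Y$ and $\nu Z=-\tau Z$.
\end{lemma}

\begin{proof}
The operator $\nu$ preserves the line of $Z$, which is $\Fil^0$. It preserves the line of $Y$, because $\iota_x$ deforms. It has trace zero, because $\det\wt V=\chi$. It remains to see that $\wt V$ is not de Rham.

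The span of $\vu_1$ and $\varpi\wt V$, taken modulo $\varpi\vu_1$, defines a class in $H^1(\Pi,\Q_2(-b))$. This class is non-zero, since by~(c) the trace of $\wt V$ is not a sum of two characters. By Lemma~\ref{lem:pi} it is non-zero on $G_2$. But $H^1_g(G_2,\Q_2(-b))=0$.
\end{proof}

Write $[\ ,\ ]$ for the alternating pairing on $\DdR(W)$. For $v\in\DdR(W)$, let $v^+\in\DdR(D^+)$ be its projection along $\Fil^0$.

\begin{lemma}\label{lem:formula}
For $s\in H^1(\Pi,F_{m+1})$ and $s'\in S_x$, we have $B_x(s,s')=[\log s,\nu((\log s')^+)]$ up to a fixed non-zero constant.
\end{lemma}

\begin{proof}
Let $\vw_i=\vu_1^i\vu_2^{n-i}$. Let $\wt F_i\subset\wt W$ be spanned over $\Q_2[\varpi]/\varpi^2$ by $\varpi\vw_{i-1}$ and the $\vw_j$ with $j\ge i$. The lower left entries of $\wt V$ are divisible by $\varpi$, so $\wt F_i$ is stable under $\Pi$. By part~2 of Lemma~\ref{lem:pi}, we can lift $s$ to $\wt s\in H^1(\Pi,\wt F_{m+1})$. The submodule $\wt F_{m+1}$ is orthogonal to $\wt F_m$. It therefore pairs with $Q=\wt W/\wt F_m$, which sits in an exact sequence
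$$0\to W/F_{m-1}\xrightarrow{\ \varpi\ }Q\to W/F_m\to0.$$

Put $v=(\log s')^+$. Then $s'$ is represented by $d\Omega$, where $\Omega\in D^+[1/t]$ has polar part $v$. Lift $\Omega$ to $\wt\Omega\in\wt D^+[1/t]$, and lift $d\Omega$ to a cocycle $\wt s\,'$ of $\wt D^+$. Then
$$\wt s\,'-d\wt\Omega=\varpi\xi$$
for a cocycle $\xi$ of $D^+[1/t]$. The module $\Ddif^+(\wt D^+)$ has no $\Gamma$-cohomology, because the weights are positive. So the expansion of $\wt s\,'$ at a large level is $(\gamma-1)\wt\omega$ for a unique $\wt\omega$ in that module. The element $\wt\Omega-\wt\omega$ of $\Ddif(\wt D^+)$ lifts $v$, and $\gamma-1$ sends it to the expansion of $-\varpi\xi$. By the definition of $\nu$, the class of $\xi$ in $H^1(\Gamma,\Ddif(D^+))$ is $-\nu(v)$.

The weights of $W/F_m$ are at most zero, so the image of $v$ in $\DdR(W/F_m)$ lies in $\Fil^0$. Hence the image of $\Omega$ in $D(W/F_m)[1/t]$ has no poles. We may therefore write the image of $\wt\Omega$ in $D(Q)[1/t]$ as $\Omega_0+\varpi\Omega_1$, with $\Omega_0\in D(Q)$ and $\Omega_1\in D(W/F_{m-1})[1/t]$. In the Herr complex of $D(Q)$ we get
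$$\wt s\,'-d\Omega_0=\varpi y,\qquad y=\xi+d\Omega_1.$$
Here $y$ is a cocycle of $D(W/F_{m-1})$, since the left side has no poles. The second equation shows that $\exp^*y$ is the image of $-\nu(v)$. The first shows that $\langle\wt s,\wt s\,'\rangle=\varpi\langle s,y\rangle$. The lemma follows from the adjointness of $\exp$ and $\exp^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairing}]
Both forms are alternating, and $H^1(\Pi,F_{m+1})$ has codimension at most one in $S_x$. So it suffices to compute $[h_r,\nu(h_s^+)]$ for $r\ge1$ and $s\ge0$. Since $X=Y-Z$,
$$h_s=\sum_i(-1)^{m+s-i}\binom{m+s}{i}Y^iZ^{n-i}.$$
The terms with $i\ge m$ make up $h_s^+$, and $\nu$ multiplies $Y^iZ^{n-i}$ by $(2i-n)\tau$. Up to a common factor, the only non-zero pairings of monomials are
$$[Y^{n-i}Z^i,Y^iZ^{n-i}]=(-1)^i\binom ni^{-1}.$$
Put $i=m+l$. We find that, up to a non-zero constant independent of $r$ and $s$,
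$$[h_r,\nu(h_s^+)]=d_rd_s\sum_{l=0}^s\frac{(-1)^l(2l+1)}{(s-l)!\,(r+1+l)!}.$$
Now $\sum(-1)^l(2l+1)y^l=(1-y)/(1+y)^2$. So $(r+s+1)!$ times the last sum is the coefficient of $y^s$ in $(1-y)(1+y)^{r+s-1}$. This coefficient is $(r-s)(r+s-1)!/(r!\,s!)$, and the sum equals
$$\frac{1}{r!\,s!}\cdot\frac{r-s}{(r+s)(r+s+1)}.$$
It remains to account for the factor in front of the sum. The product of the binomial coefficients is
$$\binom{m+s}{i}\binom{m+r}{n-i}\binom ni^{-1}=\frac{(m+r)!\,(m+s)!}{n!\,(s-l)!\,(r+1+l)!},$$
so the factor written $d_rd_s$ two displays above must be taken without the denominators $r!\,s!$, that is, as $(-1)^{r+s}(m+r)!\,(m+s)!$. Those denominators are supplied by the sum. Altogether, up to the same constant,
$$[h_r,\nu(h_s^+)]=(-1)^{r+s}\frac{(m+r)!\,(m+s)!}{r!\,s!}\cdot\frac{r-s}{(r+s)(r+s+1)}=\beta(h_r,h_s).\qedhere$$
\end{proof}

\subsection{Extension Classes}

We turn to Theorem~\ref{thm:limit}. The letter $C$ denotes various constants that depend only on $m$.

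We have $F_m\simeq\Sym^{m-1}V_0\otimes\theta$. Let $\ve_\theta$ be a basis of $D(\theta)$ fixed by $\varphi$, and put
$$\ve_j=\vv_1^j\vv_2^{m-1-j}\ve_\theta,\qquad \ve_j'=\vv_1^jZ^{m-1-j}\ve_\theta.$$
The group $\Gamma$ acts on $\ve_j'$ by $\eps\chi^{a_j}$. Let $T_r\subset F_{m+r}$ be the $\Pi$-stable lattice whose $(\varphi,\Gamma)$-module is spanned over $\OE$ by the $\ve_j$ with $j\ge r$.

Let $\zeta$ be a point of level $3$, and put $\sqrt2=\zeta+\zeta^{-1}$. The vectors $\sqrt2\,t^{-a_j}\ve_j'$ form a basis of $\DdR(F_m)$. For a local class $s$ we write
$$\log s=\sum_j\lambda_j(s)\,\sqrt2\,t^{-a_j}\ve_j'.$$
Up to a factor independent of $j$, we have
\begin{equation}\label{eq:h}
h_j=\mu^j\sqrt2\,t^{-a_j}\ve_j'.
\end{equation}
We first construct global classes whose leading coefficient is large.

\begin{lemma}\label{lem:lower}
For $r\in I$ there is a class $s_r\in H^1(\Pi,T_r)$ with $|\lambda_r(s_r)|\ge2^{-a_r}$.
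\end{lemma}

\begin{proof}
Put $a=a_r$, which is odd, and let $\ve$ be the image of $\ve_r$ in $D(\eps\chi^a)$. The function $(q-q^{-1})/(q^2+q^{-2})$ lies in $\OE$ and is odd in $t$. Its poles are the points $\zeta$ of level $3$, with polar part $(\zeta+\zeta^{-1})/4t$. Let $z_a$ be its image under $\partial^{a-1}$. Then $z_a$ vanishes at $q=1$, and the polar part
$$\tfrac14(a-1)!\,(\zeta+\zeta^{-1})\,t^{-a}\ve$$
of $z_a\ve$ is $\Gamma$-invariant. Hence $(\sigma-1)(z_a\ve)\in\pi\Lambda\ve$ for all $\sigma\in\Gamma$.

Put $\Omega=\sum_{l\ge0}\varphi^l(z_a\ve)$. Then $(\varphi-1)\Omega$ and all the $(\sigma-1)\Omega$ lie in $\OE\ve$. They define a class in $H^1(G_2,\Z_2(\eps\chi^a))$, whose logarithm is the displayed polar part.

The groups $H^1(\Pi,\Q_2(\eps\chi^a))$ and $H^1(G_2,\Q_2(\eps\chi^a))$ both have dimension one, so they are equal. Coboundaries also factor through $\Pi$. Thus an integral cocycle $\xi$ representing our class factors through $\Pi$. Lift $\xi(c)$ and $\xi(g)$ to elements $u_c,u_g\in T_r$. By Lemma~\ref{lem:pi}, the pair $((1-c)u_c,2u_g)$ defines a cocycle that lifts $2\xi$. Its class has $\lambda_r=\pm(a-1)!/2$.
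\end{proof}

To bound the other coefficients we work on the disc
$$\U=\{\,|q-\zeta|\le2^{-1+\eta}\,\},\qquad \eta=\frac1{4m}.$$
We write $\|\cdot\|$ for the supremum norm on $\U$, which is multiplicative. On this disc $|\pi|=2^{-1/4}$. From $2t=\log((q/\zeta)^2)$ we get $\|t\|=2^{-1+2\eta}$. The zeros of $t$ in $\U$ are $\pm\zeta$. The element $\gamma$ preserves $\U$ and interchanges these two points. This is the reason for twisting by $\eps$.

\begin{lemma}\label{lem:disc}
One has $\|\Psi\|\le2b$. Every analytic function $u$ on $\U$ satisfies
$$|u(\zeta)-u(-\zeta)|\le C\,\|(\gamma+1)u\|.$$
\end{lemma}

\begin{proof}
By induction on $b$, the function $z$ is an integral combination of the $(i-1)!\,\pi^{-i}$ with $1\le i\le b$. Since $|(i-1)!|\le i\,2^{1-i}$, we have $|z|\le2b$ wherever $|\pi|\ge1/2$. This bounds the first three terms of~\eqref{eq:Psi}, because $|q^{2^l}-1|\ge1/2$ on $\U$ for $l\le2$. For $l\ge3$ we have $q^{2^l}=\exp(2^lt)$ on $\U$, so we may use~\eqref{eq:bern}. As $|B_j/j|\le2j$, its $i$th term has norm at most $2(b+i)4^{-i}\le2b$.

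For the second claim, note that $\nabla=t\partial$ has operator norm at most $2^\eta$ on $\U$. We have $\gamma^2=\exp((\log25)\nabla)$ and $|\log25|=1/8$. It follows that
$$\|\nabla u\|=8\,\|(\gamma^2-1)u\|\le8\,\|(\gamma+1)u\|.$$
Dividing by $t$ gives $\|du/dq\|\le C\|(\gamma+1)u\|$. Now integrate the Taylor series from $\zeta$ to $-\zeta$. The distance $1/2$ between these points is smaller than the radius of $\U$, so the denominators introduced by integration cost only a bounded factor.
\end{proof}

\begin{lemma}\label{lem:upper}
If $s\in H^1(G_2,T_r)$ and $j\ge r$, then
$$|\lambda_j(s)|\le C\,b^m\,2^{-a_j+b/2+(j-r)b/4}.$$
\end{lemma}

\begin{proof}
Let $M$ be the module over $\OE$ attached to $T_r$. Represent the restriction of $s$ to $\Q_2(i)$ by a pair $(x,y)\in M^2$ with $(\gamma-1)x=(\varphi-1)y$.

We first arrange that $\psi x=0$. The class of $\psi x$ in $M/(\psi-1)$ is fixed by $\gamma$. The residue map identifies $\OE/(\psi-1)$ with $\Z_2(-1)$. So $M/(\psi-1)$ is a successive extension of at most $m$ cyclic $\Z_2$-modules, on which $\gamma-1$ acts by $-5^{a_j-1}-1$. This number is twice a unit, so the $\gamma$-invariants are killed by $2^m$. After multiplying $s$ by $2^m$ and adding a coboundary, we may assume that $\psi x=0$. Then $\psi y=y$.

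Next we bound $y$. Write $y=\sum_{j\ge r}y_j\ve_j$. We claim that
$$y_j\in\pi^{-N_j}\Lambda,\qquad N_j=1+(j-r)b.$$
Since $\vv_2=\varphi\vv_2-z\varphi\vv_1$, the equation $\psi y=y$ expresses $(1-\psi)y_j$ as an integral combination of the $\psi(z^iy_{j-i})$ with $i\ge1$. The operator $\psi$ preserves $\pi^{-N}\Lambda$ for $N\geq 1$. So by induction $(1-\psi)y_j\in\pi^{-N_j}\Lambda$. Moreover $1-\psi$ is injective on $\OE/\pi^{-N}\Lambda$ for $N\ge1$, because modulo $2$ the operator $\psi$ lowers the order of any pole of order at least two. This proves the claim. Substituting $\vv_2=Z-\Psi\vv_1$ and using Lemma~\ref{lem:disc}, we obtain on $\U$
$$y=\sum_{j\ge r}y_j'\ve_j',\qquad \|y_j'\|\le C\,b^m\,2^{(j-r)b/4}.$$

Finally we recover the logarithm from $y$. A cocycle with $\psi x=0$ is overconvergent~\cite{CC}. Hence $(x,y)=d\Omega$, where $\Omega\in D(F_{m+r})[1/t]$ has polar part $\varphi^{l-3}(\log s)$ at every large level $l$. Applying $\psi$ to $(\varphi-1)\Omega=x$ gives $\psi\Omega=\Omega$.

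The operator $\psi$ computes the value at $q^2$ from the values at $\pm q$, and the matrix of $\varphi$ and its inverse have poles only at $q=1$. So the equation $\Omega=\psi\Omega$ continues $\Omega$ meromorphically to the annulus $v(\pi)\le1/2$, with poles only at roots of unity. Since $\psi\varphi=1$, descending induction on $l$ shows that the polar part of $\Omega$ at level $3$ is $\log s$. On $\U$ we therefore have
$$\Omega=\sum_ju_j\,t^{-a_j}\ve_j',\qquad u_j \text{ analytic},\qquad u_j(\pm\zeta)=\pm\sqrt2\,\lambda_j(s).$$
The equation $(\gamma-1)\Omega=y$ persists by analytic continuation. Since $\gamma$ acts by $-1$ on $t^{-a_j}\ve_j'$, it reads
$$(\gamma+1)u_j=-t^{a_j}y_j'.$$
As $a_j\le mb$, we have $\|t\|^{a_j}\le2^{-a_j+b/2}$. The result now follows from Lemma~\ref{lem:disc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The classes $s_r$ of Lemma~\ref{lem:lower} are linearly independent, so they form a basis of $S_x$. By~\eqref{eq:h}, $\log s_r$ is a non-zero multiple of $h_r+\sum_{j>r}e_{rj}h_j$, where
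$$e_{rj}=\mu^{r-j}\lambda_j(s_r)/\lambda_r(s_r).$$
Recall that $a_j-a_r=(j-r)b$. Lemmas~\ref{lem:lower} and~\ref{lem:upper} and the bound~\eqref{eq:mu} give
$$|e_{rj}|\le C\,b^m\,2^{\,b/2-7(j-r)b/4}\le C\,b^m\,2^{-5b/4}.\qedhere$$
\end{proof}

\end{document}
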